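\documentclass[12pt]{article}
\usepackage{amsthm,amssymb,amsmath,fullpage}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cV}{\mathcal V}
\newcommand{\cI}{\mathcal I}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}}
\DeclareMathOperator{\mes}{mes}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}

\begin{document}
\title{Non-Perturbative Localization in Continuous Time\\ at a Fixed Diophantine Frequency}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

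\begin{abstract}
We prove Anderson localization for continuous Schr\"odinger operators with analytic quasiperiodic potential, wherever the Lyapunov exponent is positive, for every Diophantine frequency. With one frequency this holds for every potential and all phases outside a set of Hausdorff dimension zero. With several frequencies it holds for almost every phase and almost every analytic perturbation of any given potential. The eigenfunctions decay at the Lyapunov rate.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $V:\T\times\T^d\to\R$ be real analytic. We study the operators
\[
[H(\theta)y](t)=-y''(t)+V(t,\theta+t\omega)y(t),\qquad\theta\in\T^d,
\]
on $L^2(\R)$. The frequency $\omega\in[0,1]^d$ is fixed throughout, and we assume only that for some $c,A>0$
\begin{equation}\label{DC}
\norm{k\cdot\omega}\ge c|k|^{-A},\qquad k\in\Z^d\setminus\{0\},
\end{equation}
where $\norm\cdot$ is the distance to the integers. Let $L(E)$ be the Lyapunov exponent. A \emph{generalized eigenfunction} is a nonzero polynomially bounded solution of $H(\theta)y=Ey$. We call $H(\theta)$ \emph{localized} if every generalized eigenfunction with $L(E)>0$ satisfies
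\begin{equation}\label{decay}
\lim_{|t|\to\infty}\frac{\log(|y(t)|+|y'(t)|)}{|t|}=-L(E).
\end{equation}
Generalized eigenvalues carry the spectral measures \cite[Sec.~C.5]{Sim82}, so the spectrum in $\{L>0\}$ is then pure point. We prove two theorems.

\begin{theorem}\label{main1}
Let $d=1$. For every analytic $V$ and every Diophantine $\omega$, the operator $H(\theta)$ is localized for all $\theta$ outside a set of Hausdorff dimension zero.
\end{theorem}

For the second, fix any $b,r>0$, let $\xi_k,\xi_k'$ be independent and uniformly distributed in $[-1,1]$, and put
\[
W_\xi(x)=b\sum_{k\in\Z^{d+1}}e^{-r|k|}(\xi_k\cos2\pi k\cdot x+\xi'_k\sin2\pi k\cdot x),\qquad x\in\T^{d+1}.
\]

\begin{theorem}\label{main2}
Let $d\ge1$. For every analytic $V$, every Diophantine $\omega$ and almost every $\xi$, the operator with potential $V+W_\xi$ is localized for almost every $\theta$.
\end{theorem}

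Binder, Kinzebulatov, and Voda \cite{BKV} proved localization for these operators for almost every phase and \emph{almost every} Diophantine frequency, on energy intervals where $L>0$ for all Diophantine frequencies. Their theorem is the continuous counterpart of that of Bourgain and Goldstein \cite{BG00}. The excluded frequencies depend on the potential, and no particular $\omega$ is known to be covered. At a prescribed frequency, Fr\"ohlich, Spencer, and Wittwer \cite{FSW90} treated large cosine potentials. Some arithmetic condition is needed \cite{Liu18}, and examples with $L>0$ on part of the spectrum are given in \cite{SS91,Bje06}.

On the lattice, the problem at a fixed frequency goes back to Jitomirskaya \cite{Jit99}. For one frequency it was solved at large coupling by Cao, Shi, and Zhang \cite{CSZ26}, and in full by Ge and Jitomirskaya \cite{GJ26}, whose theorem is the discrete analogue of Theorem~\ref{main1} and is the closest earlier result. For several frequencies the known results, such as \cite{BG00,GSV16}, exclude frequencies. To our knowledge Theorem~\ref{main2} is the first non-perturbative localization result at a prescribed frequency vector with $d\ge2$, on the line or on the lattice. One expects it to hold with $W_\xi=0$. We do not prove this: for $d\ge2$ the case of \emph{every} potential remains open.

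The proof of Theorem~\ref{main1} runs as follows. Near a typical energy, the resonant phases lie on translates of boundedly many curves $\theta=g(E)$, whose derivatives converge to finitely many velocities. A double resonance produces two nearby curves of equal velocity, which are parallel to very high accuracy. We follow them until they meet a curve moving in the opposite direction, and obtain a contradiction with the simplicity of eigenvalues. This scheme, including the use of two consecutive eigenvalues at the crossing, is due to Ge and Jitomirskaya \cite[Sec.~1.3]{GJ26}. They carry it out using Aubry duality and the quantization of the acceleration, and we use neither. We construct the curves from finite volume eigenvalues, transport their parallelism by a minimum principle on the complex zero set of a Dirichlet solution, and pass through the crossing by counting small roots. The exclusion of energies with small slopes, the linear count of zeros and the use of opposite slopes come from Goldstein and Schlag \cite{GS08,GS11}; see also Han, Schlag, and Yang \cite{HSY26}.

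For $d\ge2$ the number of resonances is no longer bounded. The main step toward Theorem~\ref{main2} is to show that, for every potential, there are typically scales $N$ with at most $N^\eps$ resonant sites. At such a scale, low Fourier modes of the potential separate the resonant eigenvalues. Varying the potential in place of the frequency is an idea from \cite{Chan08,CGS06}.

Sections~\ref{s:transfer}--\ref{s:semi} contain the preliminary estimates, and Section~\ref{s:lines} constructs the curves. Resonances are eliminated in Section~\ref{s:one} for $d=1$ and in Section~\ref{s:many} for general $d$. The theorems are deduced in Section~\ref{s:proof}.

\section{Transfer Matrices}\label{s:transfer}

For $I=[t_-,t_+]$, let $M_I(\theta,E)$ be the matrix sending $(y,y')(t_-)$ to $(y,y')(t_+)$ for solutions of $H(\theta)y=Ey$. Then
\[
L(E)=\lim_{n\to\infty}\frac1n\int_{\T^d}\log\norm{M_{[0,n]}(\theta,E)}\,d\theta .
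\]
Let $f_I$ be the upper right entry of $M_I$. The zeros of $f_I(\theta,\cdot)$ are the eigenvalues of the Dirichlet restriction $H_I(\theta)$. For real $\theta$ they are simple, analytic and uniformly Lipschitz in $\theta$, and at most $C(1+|I|)$ of them lie below a fixed level. For $m\in\Z$ we have $M_{I+m}(\theta,E)=M_I(\theta+m\omega,E)$.

The set $\{L>0\}$ is open by \cite[Prop.~3.2]{BKV}. We fix a compact interval $\cJ$ in it and work with energies in a small neighborhood of $\cJ$, on which $L\ge\gamma>0$. Constants $c,C$ may depend on $V,\omega,\cJ$ and may change from line to line.

\begin{proposition}[\cite{BKV}]\label{quoted}
There are $\sigma,\kappa\in(0,1/2]$ with the following properties.

(a) $\mes\{\theta:\log\norm{M_I(\theta,E)}<|I|L(E)-|I|^{1-\sigma}\}\le Ce^{-c|I|^\sigma}$.

(b) For large $n$ and $I=[0,n]$, this set lies in a semialgebraic set $\mathcal S_n(E)$ of degree at most $n^C$ and measure at most $Ce^{-cn^\sigma}$. Among any $n^{1/\kappa}/2$ consecutive points $\theta+m\omega$, one is outside $\mathcal S_n(E)$.

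(c) Let $\varpi(w)=\exp(-(\log1/w)^{\sigma/3})$. If $w$ is small, $E_0$ is real, and $|\operatorname{Im}\theta|,|E-E_0|\le w$, then
\begin{equation}\label{upper}
\log\norm{M_I(\theta,E)}\le|I|(L(E_0)+\varpi(w))+C(1+|I|)^{1-\sigma}.
\end{equation}
In particular $|L(E)-L(E_0)|\le\varpi(|E-E_0|)$ for real $E$.
\end{proposition}

Part (a) is Theorem~3.1 and Proposition~3.2 of \cite{BKV}, and (b) follows from Lemmas~6.4 and~6.5 there. Proposition~3.11 there gives (c), without $\varpi$, for $|I|\le\exp(c(\log1/w)^{\sigma/2})$. Longer intervals are cut into pieces of that length.

We also use the following standard facts.
\begin{itemize}
\item By \eqref{DC}, the points $m\omega$, $|m|\le\delta^{-C}$, are $\delta$-dense in $\T^d$.
\item A subset of $\R^n$, $n\le3$, defined by boundedly many polynomial inequalities of degree at most $B$ has at most $CB^C$ connected components \cite[Ch.~9]{Bou05}.
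\item In the unit disk, a subinterval of $[-1/2,1/2]$ of length $\delta$ has harmonic measure at least $c/\log(2/\delta)$ at every point $|z|\le1/2$. A subset of $[-1/2,1/2]$ of measure at least $c'$ has harmonic measure at least $c(c')$ there.
\item Cartan's estimate \cite[Lem.~5.2, 5.3]{BKV}: if $|\varphi|\le1$ is analytic on the unit polydisk and $|\varphi(0)|\ge e^{-\lambda}$, then for large $T$ we have $|\varphi|\ge e^{-CT\lambda}$ on $(-1/6,1/6)^d$ outside a set of measure $C\exp(-T^{1/d})$.
\end{itemize}

\section{Green's Function and Quasimodes}\label{s:green}

A \emph{point} is a real pair $x=(\theta,E)$. Fix $h$, the reciprocal of an integer, so small that $|f_{[t,t+h]}(x)|\ge h/2$ for all $t$ and $x$. A \emph{box} is an interval of length at least $1$ with endpoints in $h\Z$. A long interval $I$ is \emph{good} at $x$ if
\[
\log|f_I(x)|\ge|I|L(E)-|I|^{1-\sigma/2}.
\]
An \emph{$\eta$-quasimode} of $x$ in $I$ is a real unit vector $\phi\in H^2(\R)$, supported in $I$, with $\norm{(H(\theta)-E)\phi}\le\eta$. If all unit vectors of a $p$-dimensional space are $\eta$-quasimodes in $I$, then $H_I(\theta)$ has $p$ eigenvalues within $\eta$ of $E$.

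Suppose that $\log|f_I(x)|\ge|I|L(E)-\Delta$ with $\Delta\ge|I|^{1-\sigma/2}$ and $|I|$ large. Writing Green's function in terms of the two Dirichlet solutions and using \eqref{upper}, we get for $u\in H^2(I)$
\begin{multline}\label{poisson}
|u(t)|+|u'(t)|\le e^{2\Delta}\Big(e^{-L(E)(t-t_-)}|u(t_-)|+e^{-L(E)(t_+-t)}|u(t_+)|\\+\norm{(H(\theta)-E)u}_{L^2(I)}\Big).
\end{multline}
Thus a solution can be cut off in the middle of a good interval $J$ with an error $e^{-c|J|}$, relative to its size at the ends of $J$. We say that a box $\Lambda$ is \emph{sealed} at $x$ by $J_\pm$ if $J_\pm$ are disjoint good boxes forming its initial and final segments. An eigenfunction of $H_\Lambda(\theta)$ with eigenvalue $E$ is then exponentially small on the outer three quarters of $J_\pm$. Cutting it off gives an $e^{-c\min|J_\pm|}$-quasimode in $\Lambda$.

The next lemma is a continuous version of the spectral form of the large deviations estimate in \cite{GS08,GS11}.

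\begin{lemma}\label{spectral}
If $|I|$ is large and $\dist(E,\spec H_I(\theta))\ge\delta:=\exp(-|I|^{\sigma/2})$, then $I$ is good at $(\theta,E)$.
\end{lemma}
\begin{proof}
For complex $z$ with $|z-\theta|\le c\delta$ we have $\norm{(H_I(z)-E)^{-1}}\le2/\delta$. By Proposition~\ref{quoted}(a) there is a real $\theta'$ within $c\delta/10$ of $\theta$ with $\log\norm{M_I(\theta',E)}\ge|I|L(E)-|I|^{1-\sigma}$. At $\theta'$, the solutions with boundary values $(1,0)$ and $(0,1)$ have $H^2$-norm at most $C/\delta$. Up to sign, their derivatives at the endpoints are $1/f_I$ and the diagonal entries of $M_I$ divided by $f_I$. Since $\det M_I=1$, it follows that $\norm{M_I}\le C\delta^{-2}|f_I|$ at $(\theta',E)$. Now apply Harnack's inequality to the positive harmonic function
\[
\zeta\mapsto|I|L(E)+C|I|^{1-\sigma}-\log|f_I(\theta+\zeta(\theta'-\theta),E)|,\qquad|\zeta|<5.\qedhere
\]
\end{proof}

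\begin{lemma}\label{frequent}
Let $k$ be a large integer. If $\theta\notin\mathcal S_k(E)$, then one of the boxes $[ih,k-jh]$, $i,j\in\{0,1\}$, is good at all points within $e^{-k}$ of $(\theta,E)$. Hence, for any $x$, every interval of length $k^{1/\kappa}$ contains a box of length between $k-1$ and $k$ that is good at all points within $e^{-k}$ of $x$.
\end{lemma}
\begin{proof}
By the choice of $h$, the four values of $f$ are the entries of $M_{[0,k]}$ in two uniformly nondegenerate bases. So one of them has modulus at least $c\norm{M_{[0,k]}}$. By \eqref{upper} with $w=e^{-\sqrt k}$ and Cauchy's estimate, moving the point by $e^{-k}$ changes it by a factor $1+o(1)$. The second statement follows from Proposition~\ref{quoted}(b).
\end{proof}

\begin{lemma}\label{cutting}
Let $k$ be large. If $x$ has an $e^{-k}$-quasimode in $I$, then it has an $e^{-ck}$-quasimode in a subinterval of $I$ of length at most $3k^{1/\kappa}$.
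\end{lemma}
\begin{proof}
Let $\phi$ be the quasimode. Choose a good box in every second interval of a partition of $\R$ into intervals of length $k^{1/\kappa}$. Take a smooth partition of unity $\chi_i$ whose transitions lie in the middles of these boxes. By \eqref{poisson} and $\norm\phi_{H^1}\le C$ we have $\sum\norm{(H(\theta)-E)\chi_i\phi}^2\le e^{-ck}$, while $\sum\norm{\chi_i\phi}^2\ge1/2$.
\end{proof}

\begin{lemma}\label{clean}
There is $C_2\ge2$ with the following property. Let $\delta$ be small, $|I|\ge(\log1/\delta)^{2C_2}$, and suppose $x$ has no $\delta$-quasimode in $I$. Then $I$ contains a box, with endpoints within $(\log1/\delta)^{C_2}$ of those of $I$, that is good at all points within $\delta^C$ of $x$.
\end{lemma}
\begin{proof}
Let $k=\lceil C\log1/\delta\rceil$. By Lemma~\ref{frequent}, we can move the endpoints of $I$ inward by at most $k^{1/\kappa}$ to get a box $I'$ that is sealed at all points within $e^{-k}$ of $x$. A zero of $f_{I'}$ in this neighborhood would give a $\delta$-quasimode of $x$. So Lemma~\ref{spectral} applies to $I'$ at all points within $e^{-k}/4$ of $x$.
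\end{proof}

The following is the level repulsion estimate of \cite[Lem.~4.1]{FSW90}.

\begin{lemma}\label{repulsion}
Let $I\subset\Lambda$, $|I|\ge1$. Suppose that on a real two-dimensional subspace of the domain of $H_\Lambda(\theta)$ we have $\norm{(H_\Lambda(\theta)-E)u}\le\eta\norm u$ and $\norm u_{L^2(I)}\ge\norm u/2$. Then $\eta\ge e^{-C|I|}$.
\end{lemma}
\begin{proof}
The Wronskian of an orthonormal basis vanishes on $\partial\Lambda$, so it is at most $2\eta$ everywhere. Hence some unit vector has Cauchy data of size $C\sqrt\eta$ at a given point of $I$. By Gr\"onwall's inequality its norm on $I$ is at most $e^{C|I|}(\sqrt\eta+\eta)$.
\end{proof}

\begin{lemma}\label{generalized}
Let $y$ be a generalized eigenfunction at $x=(\theta,E)$.

(a) For large $n$, the point $x$ has an $e^{-cn^\kappa}$-quasimode in $[-n,n]$.

(b) There are semialgebraic sets $\mathcal B(E^*,\delta)\subset\T^d$, independent of $x$ and $y$, of degree at most $(\log1/\delta)^C$ and measure at most $\exp(-c(\log1/\delta)^{\sigma/2})$, such that $\theta\in\mathcal B(E^*,\delta)$ whenever $|E-E^*|\le\delta\le\delta_0(y)$.

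(c) Let $\alpha_0=1/(2C_2)$. If for all large $n$ the point $x$ has no $\exp(-n^{\alpha_0})$-quasimode in either of the intervals $\pm[\sqrt n,2n]$, then $y$ satisfies \eqref{decay}.
\end{lemma}
\begin{proof}
For (a), cut off $y$ in good boxes inside $\pm[n/2,n]$, using Lemma~\ref{frequent}. For (b), let $n=\lfloor\sqrt{\log1/\delta}\rfloor$ and $\mathcal B=\mathcal S_{2n}(E^*)+n\omega$. If $\theta\notin\mathcal B$, then a box with endpoints within $h$ of $\pm n$ is good at $x$. Then \eqref{poisson} gives $|y(0)|+|y'(0)|\le e^{-cn}$, which is false for large $n$. For (c), Lemma~\ref{clean} and \eqref{poisson} give $|y(t)|+|y'(t)|\le e^{-L(E)|t|+o(|t|)}$. The reverse inequality follows from \eqref{upper} and $\norm{M_I^{-1}}=\norm{M_I}$.
\end{proof}

\section{Semialgebraic Sets}\label{s:semi}

In the first lemma the potential depends on a parameter $u\in[-1,2]$. This is either the phase, when $d=1$, or the coefficient of an added function bounded by a constant. Energies range over a fixed bounded interval.

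\begin{lemma}\label{approx}
Let $s$ be large and $1\le|\Lambda|\le s$. There are a semialgebraic set $Z\supset\{(u,E):f_\Lambda=0\}$ and rational functions $p_1,p_2$, all of degree at most $s^C$, with the following property. To each connected subset of $Z$ there corresponds a single eigenvalue $e(u)$ of $H_\Lambda$ such that, on that subset,
\[
|E-e(u)|+|p_1-e'(u)|+|p_2-e''(u)|\le e^{-s^2/2}.
\]
\end{lemma}
\begin{proof}
The function $f=f_\Lambda$ is bounded by $e^{Cs}$ in a fixed complex neighborhood of the rectangle. Truncating its Chebyshev series gives a real polynomial $P$ of degree at most $s^C$ that approximates $f$ and its derivatives of order at most two within $e^{-s^2}$. At a real zero, the Dirichlet solution $v$ satisfies $v'(t_+)\partial_Ef=\int_\Lambda v^2$, so $|\partial_Ef|\ge2e^{-Cs}$. Put
\[
Z=\{|P|\le e^{-s^2},\ |\partial_EP|\ge e^{-Cs}\},
\]
and let $p_1,p_2$ be the formulas of implicit differentiation applied to $P$. Each point of $Z$ is within $e^{-s^2+Cs}$ of a zero of $f(u,\cdot)$. These zeros are $e^{-Cs}$-separated by Lemma~\ref{repulsion}, and the claim follows.
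\end{proof}

From here to the end of Section~\ref{s:one} we take $d=1$. Put
\[
\alpha=\kappa/4,\qquad\delta_s=\exp(-(\log s)^{4/\sigma}).
\]

\begin{lemma}\label{regular}
For large $s$ there is a union $\mathcal E_s$ of at most $s^C$ intervals of length at most $C\delta_s$ such that the following hold for $E_0\in\cJ\setminus\mathcal E_s$ and all boxes $\Lambda$ of length at most $s$.

(a) Over $|E-E_0|\le\delta_s^2$, the real zero set of $f_\Lambda$ is a disjoint union of graphs $\theta=G(E)$, called \emph{branches}. There are at most $Cs$ of them modulo $1$, and $c\le|G'|\le\delta_s^{-1}$, $|G''|\le\delta_s^{-4}$.

(b) If $|E-E_0|,\eta\le\delta_s^2/2$ and $H_\Lambda(\theta)$ has $p$ eigenvalues within $\eta$ of $E$, then $p$ branches satisfy $|G(E)-\theta|\le\eta/\delta_s$.

(c) If $G,\tilde G$ are branches of two such boxes and $|G'(E_0)-\tilde G'(E_0)|\le e^{-s^\alpha}/2$, then $|G'-\tilde G'|\le2e^{-s^\alpha}$ for $|E-E_0|\le\delta_s^2$.
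\end{lemma}
\begin{proof}
Up to integer translations there are at most $Cs$ boxes. For each, consider the subsets $\{|p_1|\le2\delta_s\}$ and $\{\pm p_2\ge1/(2\delta_s)\}$ of $Z$. They have at most $s^C$ components. Each component projects to an energy interval of length at most $C\delta_s$: in the first case because $|e'|\le3\delta_s$, and in the second because $|e'|\le C$ limits its length in $\theta$. Put the $\delta_s$-neighborhoods of these intervals into $\mathcal E_s$. Then $|e'|\ge\delta_s$ and $|e''|\le1/\delta_s$ wherever $|e-E_0|\le\delta_s$. This gives (b), and (a) except for the number of branches. For that, note that $f_\Lambda(\cdot,E_0)$ is periodic, is bounded by $e^{Cs}$ on a fixed strip, and has derivative at least $e^{-Cs}$ in modulus at a real zero. Jensen's formula bounds its real zeros by $Cs$.

For (c), consider for each pair of boxes the set of $(u,\tilde u,E)$ with
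\[
(u,E)\in Z,\quad(\tilde u,E)\in\tilde Z,\quad|p_1|,|\tilde p_1|\ge\delta_s/2,\quad|1/p_1-1/\tilde p_1|\le e^{-s^\alpha}.
\]
Each of its $s^C$ components follows one pair of monotone arcs of eigenvalues and projects to an energy interval. Add the $\delta_s$-neighborhoods of the endpoints of these intervals to $\mathcal E_s$. We may assume $G(E_0),\tilde G(E_0)\in[0,1]$. The component containing $(G(E_0),\tilde G(E_0),E_0)$ then projects over the whole window, where it follows $(G,\tilde G)$.
\end{proof}

We call $E_0\in\cJ$ \emph{regular} if it belongs to only finitely many $\mathcal E_s$.

\section{Lines and Their Velocities}\label{s:lines}

In this section and the next, $E_0$ is regular and is a generalized eigenvalue of some $H(\theta)$. Constants may depend on $E_0$, and $s$ is a large integer. Put
\[
\rho_s=\exp(-(\log s)^{1+4/\sigma}),\qquad W_s=[E_0-\rho_s^2,E_0+\rho_s^2].
\]
Note that $\rho_s$ is smaller than any fixed power of $\delta_{Cs}$.

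\begin{lemma}\label{counting}
There is a constant $K$ with the following property. Let $E\in W_s$ and $\eta\le\delta_{4s}^3$. Suppose that $(\theta_i,E)$ has a $p_i$-dimensional space of $\eta$-quasimodes in $[-s,s]$, and that the phases $\theta_i+m\omega$, $|m|\le s$, are at mutual distances greater than $2\eta/\delta_{4s}$. Then $\sum p_i\le K$.
\end{lemma}
\begin{proof}
Each phase $\theta_i+m\omega$ is within $\eta/\delta_{4s}$ of $p_i$ branches of $[-2s,2s]$. There are at most $Cs$ branches.
\end{proof}

Let $x=(\theta,E)$ with $E\in W_s$. By Lemma~\ref{counting} and \eqref{DC}, one of the intervals $4js+[-s,s]$, $1\le j\le K+1$, carries no $\delta_{4s}^3$-quasimode of $x$. The same holds on the left. By Lemma~\ref{clean}, there is a box
\begin{equation}\label{sealedbox}
[-s,s]\subset\Lambda\subset[-C_1s,C_1s]
\end{equation}
that is sealed, by boxes of length at least $s$, at all points within $\rho_s$ of $x$. Hence any branch $g$ of $\Lambda$ with $|g(E)-\theta|\le\rho_s/2$ has the following property, for a fixed $c_1>0$:
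\begin{center}
for all $E'\in W_s$, the point $(g(E'),E')$ has an $e^{-c_1s}$-quasimode in $[-C_1s,C_1s]$.
\end{center}
We call a branch of a box in $[-C_1s,C_1s]$ with this property an \emph{$s$-line}.

\begin{lemma}\label{existence}
Let $E\in W_s$.

(a) If $(\theta,E)$ has an $\eta$-quasimode in $[-s,s]$ and $\eta\le\rho_s^2$, then $|g(E)-\theta|\le\eta/\rho_s$ for some $s$-line $g$.

(b) If $(\theta,E)$ has an $\eta$-quasimode in any interval $I$ and $\eta\le\rho_s^C$, then $\norm{\theta+m\omega-g(E)}\le\eta^c+e^{-cs^\kappa}$ for some $s$-line $g$ and some integer $m$ within distance $s$ of $I$.
\end{lemma}
\begin{proof}
For (a), apply Lemma~\ref{regular}(b) to the box \eqref{sealedbox}. For (b), first apply Lemma~\ref{cutting} with $k=\lfloor\min(\log1/\eta,(s/3)^\kappa)\rfloor$ and translate.
\end{proof}

\begin{lemma}\label{slopes}
Let $g$ be an $s$-line and $m\in\Z$.

(a) If $G$ is a branch of a box $B\supset m+[-C_1s,C_1s]$ with $|B|\le S$, and $\norm{G(E_0)-g(E_0)+m\omega}\le\eta$, then $|G'(E_0)-g'(E_0)|\le\rho_S^{-3}(\eta+e^{-c_1s})^{1/2}$.

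(b) If $\tilde g$ is an $\tilde s$-line, $\tilde s\ge s$, $S\ge4C_1\tilde s+2|m|$, and $\norm{\tilde g(E_0)-g(E_0)+m\omega}\le\eta$, then $|\tilde g'(E_0)-g'(E_0)|\le\rho_S^{-4}(\eta+e^{-c_1s})^{1/2}$.
\end{lemma}
\begin{proof}
(a) Take $m=0$ and $\beta=(\eta+e^{-c_1s})^{1/2}$. We may assume $\beta\le\rho_S^2$, since otherwise the bound is trivial. At each $E\in[E_0,E_0+\beta]$ some branch of $B$ is within $\beta^2/\delta_S$ of $g(E)$. So one branch $G_1$ is this close at two energies at least $\beta/(CS)$ apart. The bounds on second derivatives give
\[
|G_1'(E_0)-g'(E_0)|\le\beta/\rho_S,\qquad|G_1(E_0)-G(E_0)|\le\beta^2/\rho_S.
\]
The function $G_1-G$ does not change sign. Its Taylor expansions at $E_0\pm\beta$ therefore show that $|G_1'(E_0)-G'(E_0)|\le2\beta/\rho_S$.

(b) Take a box of length at most $S$ containing the supports of the quasimodes of both lines. Apply (a) to both lines and to a branch of this box within $e^{-c_1\tilde s}/\delta_S$ of $\tilde g(E_0)$. If $e^{-c_1\tilde s}>\delta_S^2/2$, the bound is trivial.
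\end{proof}

\begin{proposition}\label{velocities}
There is a finite set $\cV\subset\R\setminus\{0\}$, containing numbers of both signs, such that the following hold for large $s$.

(a) Every $s$-line $g$ has a \emph{velocity} $v\in\cV$ with $|g'(E_0)-v|\le Ce^{-s^{\kappa/2}}$, and $g'=v+o(1)$ on $W_s$. The difference of two $s$-lines of equal velocity varies by at most $e^{-s^\alpha}$ on $W_s$.

(b) There are $s$-lines $g_1,\dots,g_q$, $q\le K$, whose velocities exhaust $\cV$, with the following property. If $E\in W_s$, $\eta\le\rho_s^C$, and $(\theta,E)$ has an $\eta$-quasimode in $I$, then
\begin{equation}\label{types}
\norm{\theta+m\omega-g_i(E)}\le\eta^c+3e^{-s^\alpha}
\end{equation}
for some $i$ and some integer $m$ within distance $Cs$ of $I$.
\end{proposition}
\begin{proof}
Let $\cV_s$ be the set of values $g'(E_0)$ of $s$-lines. It is nonempty by Lemmas~\ref{generalized}(a) and~\ref{existence}(a). Let $s\le\tilde s\le2s$. Apply Lemma~\ref{existence}(b) at either scale to a quasimode of a line of the other scale, and then Lemma~\ref{slopes}(b). This shows that $\cV_s$ and $\cV_{\tilde s}$ are within Hausdorff distance $e^{-s^{\kappa/2}}$. So $\cV_s$ converges at the stated rate to a compact set $\cV$, and $|v|\ge c$ on $\cV$.

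Choose a maximal family of $s$-lines with $\norm{g_i(E_0)-g_j(E_0)+m\omega}>e^{-s^\alpha}$ for $i\ne j$ and $|m|\le2C_1s$. It has $q\le K$ members by Lemma~\ref{counting}. By maximality and Lemma~\ref{slopes}(b), the set $\cV_s$ lies within $o(1)$ of $q$ points. So $\cV$ is finite. Now (a) follows from Lemma~\ref{regular}(a),(c), and (b) follows from (a), maximality and Lemma~\ref{existence}(b).

Suppose that all velocities are positive; the other case is symmetric. Let $B=[-S,S]$ with $S=s^3$, and let $g$ be an $s$-line. By Lemma~\ref{slopes}(a), $B$ has an increasing branch near $g-m\omega$ for each $|m|\le S/2$, and these branches are distinct modulo $1$. Eigenvalues are periodic in $\theta$, so $B$ also has at least $S$ decreasing branches $G$.

For such a $G$, Lemmas~\ref{existence}(b) and~\ref{slopes}(a) show that $(G(E_0),E_0)$ has no $\rho_S^C$-quasimode in $B$ at distance $Cs$ from $\partial B$. By Lemma~\ref{clean} and \eqref{poisson}, normalized eigenfunctions of $H_B$ at all points within $e^{-cs}$ of it are at most $e^{-cs}$ at distance $C's$ from $\partial B$. Cutting off, we see that $G(E_0)$ is within $e^{-cs}$ of one of the $Cs$ branches of the two end segments of $B$ of length $2C's$. Hence $cs^2$ of the phases $G(E_0)$ lie within $e^{-cs}$ of one of them. At that phase $H_B$ has $cs^2$ orthonormal eigenfunctions $\psi_j$ of bounded energy, concentrated within $C's$ of $\partial B$. This is impossible, because $\sum_j|\psi_j(t)|^2\le C$ by Sobolev's inequality on their span.
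\end{proof}

\section{Elimination of Resonances: One Frequency}\label{s:one}

\begin{proposition}\label{separation}
There is a constant $C_0$ for which the following is impossible: a sequence of triples $(\theta,\eps,n)$, with $\eps\downarrow0$, $n\ge100$ and $\log\log n=o(\log\log1/\eps)$, such that both $(\theta,E_0)$ and $(\theta+\eps,E_0)$ have $\eps^{C_0}$-quasimodes in $[-n,n]$.
\end{proposition}

\begin{proof}
Take $C_0=2/c$, with $c$ from \eqref{types}, and suppose that there is such a sequence. We suppress its index and pass to subsequences freely.

Put $\Omega=1/\eps$. Call a sequence $X$ \emph{short} if $\log\log(|X|+100)=o(\log\log\Omega)$, and \emph{tiny} if $|X|\le\exp(-(\log\Omega)^c)$ for some $c>0$. If $X\ge2$ is short, then so is $\exp((\log X)^C)$, and both are less than $\Omega$. A tiny sequence stays tiny when multiplied by a short one. If $1/X$ is not short, then $X$ is tiny along a subsequence. Together with \eqref{DC}, this shows that for any sequence $\vartheta\in\T$ we may assume:
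\begin{equation}\label{dichotomy}
\parbox{.85\textwidth}{At most one short integer $m$ makes $\norm{\vartheta+m\omega}$ tiny. For every short $N$ there is a short $N'$ such that $\norm{\vartheta+m\omega}\ge1/N'$ for all other $|m|\le N$.}
\end{equation}
Indeed, if such an $m$ exists along a subsequence, we pass to that subsequence.

\step{Step 1. Clusters.}
Choose a short $\ell\ge n$ with $\log\log\ell\ge\sqrt{\log\log\Omega}$. For all fixed $c,C$,
\begin{equation}\label{negligible}
\ell^{-c}+\varpi(2/\ell)=o((\log\Omega)^{-C}),\qquad e^{-\ell^c}=o(\eps^C).
\end{equation}
Take $g_1,\dots,g_q$ from Proposition~\ref{velocities} with $s=\ell$, and let $v_i$ be their velocities. From now on a \emph{line} is a curve $\theta=g_j(E)-m\omega$, and $m$ is its \emph{site}. Its points have $e^{-c_1\ell}$-quasimodes in $m+[-C_1\ell,C_1\ell]$.

Apply \eqref{dichotomy} to all differences $g_i(E_0)-g_j(E_0)$. The \emph{cluster} of $g_i$ consists of the lines with short sites that are at a tiny distance from $g_i$ at $E_0$. By Lemma~\ref{slopes}(b) they have velocity $v_i$. By Proposition~\ref{velocities}(a) they stay at a tiny distance from $g_i$ on $W_\ell$. Choose a short integer $R_0\ge C\ell$ such that all sites of all clusters lie in $[-R_0/4,R_0/4]$, and put $R=R_0^2$. Let $x_i=(g_i(E_0),E_0)$. By \eqref{types} and \eqref{dichotomy}:
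\begin{equation}\label{isolated}
\parbox{.85\textwidth}{For every short $N$ there is $\delta$, with $1/\delta$ short, such that $x_i$ has no $\delta$-quasimode in $\pm[R_0/2,N]$.}
\end{equation}

\step{Step 2. Nets.}
An \emph{$R_0$-net} for a box $\Lambda\ni0$ is a family of at most $C\log|\Lambda|$ boxes $I\subset\Lambda$ of length at least $R_0$ with the following property. Each $t\in\Lambda$ with $|t|\ge R_0$ lies in some $I$ with $|I|\ge|t|/4$, at distance at least $|I|/10$ from those endpoints of $I$ that are interior to $\Lambda$.

Let $x$ be a real zero of $f_\Lambda$ at which $\log|f_I|\ge|I|(L(E)-\gamma/50)$ for all $I$ in the net. By \eqref{poisson}, the normalized eigenfunction satisfies
\[
|y(t)|+|y'(t)|\le e^{-c|t|},\qquad|t|\ge R_0.
\]
We call a zero with this bound \emph{$R_0$-localized}. By Lemma~\ref{repulsion}, two $R_0$-localized eigenvalues of $H_\Lambda(\theta)$ differ by at least $e^{-CR_0}$.

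Suppose that a point $x$ has no $\delta$-quasimode in $\pm[R_0/2,4N]$, where $1/\delta$ is short and $N\ge10R_0$. Apply Lemma~\ref{clean} to the intervals $\pm[2^{k-1}R_0,2^{k+1}R_0]$ with $k\ge0$ and $2^{k+1}R_0\le4N$. We obtain a box $[-N,N]\subset\Lambda\subset[-4N,4N]$ with an $R_0$-net that is good at all points within $\delta^C$ of $x$. The same construction works with any larger scale in place of $R_0$.

\step{Step 3. Core branches.}
For each $i$, apply Step 2 at $x_i$ with $N=R$, and call the box $\Lambda_i$. Choose $w\le\rho_{8R}^5$, with $1/w$ short, so small that two things hold for all $i$. The net of $\Lambda_i$ is good within $\sqrt w$ of $x_i$, and lines outside the cluster with sites $|m|\le10R$ do not come within $2\sqrt w$ of $x_i$.

The zeros of $f_{\Lambda_i}$ within $\sqrt w$ of $x_i$ are then $R_0$-localized. By \eqref{types} they are at a tiny distance from the graph of $g_i$. They lie on branches $G_1<\dots<G_p$, the \emph{core branches} of the cluster. We have $p\le K$ by Lemma~\ref{counting}, and $G_{a+1}-G_a\ge e^{-CR_0}$ by Step 2. Within distance $Cw$ of $x_i$, Lemma~\ref{regular}(b) gives the following.
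\begin{itemize}
\item[(i)] Points of core branches have $e^{-cR}$-quasimodes in $[-R,R]$. Every line of the cluster is within $\Omega e^{-c_1\ell}=o(\eps)$ of a core branch.
\item[(ii)] An $R_0$-localized zero of any box containing $[-R,R]$ is within $e^{-cR}$ of exactly one core branch. Different eigenvalues at the same phase go with different core branches.
\end{itemize}
By hypothesis and \eqref{types}, two lines with sites $O(\ell)$ are at distance $\eps(1+o(1))$ at $E_0$. After a translation they belong to one cluster, say that of $g_1$. By (i), two consecutive core branches of this cluster are at least $\eps/(2K)$ apart at $E_0$. We assume $v_1>0$; the other case is symmetric.

\step{Step 4. The crossing.}
Choose $j$ with $v_j<0$. For $|E-E_0|\le w^3$, the function $g_1-g_j$ sweeps an interval of length $cw^3$. So some line $g_j-m_0\omega$, with $m_0$ short, meets $g_1$ at a point $x_*=(\theta_*,E_*)$ with $|E_*-E_0|\le w^3$.

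Apply \eqref{dichotomy} to the differences $\theta_*-g_i(E_*)$. Let $\cR$ be the set of lines with short sites that pass at a tiny distance from $x_*$. Lines of equal velocity are parallel up to $e^{-\ell^\alpha}$. Hence $\cR$ is a union of translated clusters, at most one for each velocity.

Choose a short $M\ge10R$ such that the sites of $\cR$ lie in $[-M/10,M/10]$, and a short $N$ with $\log N/\log M\to\infty$. By \eqref{types} and \eqref{dichotomy}, Step 2 applies at $x_*$ with $M$ in place of $R_0$. It gives a box $[-N,N]\subset\Lambda\subset[-4N,4N]$ with an $M$-net. Choose $r\le w^{8}$, with $1/r$ short, so that this net is good within $\sqrt r$ of $x_*$, and lines outside $\cR$ with sites $|m|\le10N$ do not come within $2\sqrt r$ of $x_*$. In the $\sqrt r$-neighborhood of $x_*$ we then have:
\begin{equation}\label{picture}
\parbox{.85\textwidth}{Each zero of $f_\Lambda$ is $M$-localized and within $4e^{-\ell^\alpha}$ of a line of $\cR$. At each point $(\theta,E)$ of such a line, $\dist(E,\spec H_\Lambda(\theta))\le e^{-c_1\ell}$.}
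\end{equation}
So the eigenvalues of $H_\Lambda(\theta_*)$ within $\sqrt r$ of $E_*$ are at a tiny distance from $E_*$. They continue to eigenvalues $e_1(\theta)<\dots<e_D(\theta)$ for $|\theta-\theta_*|\le10r$, with gaps at least $e^{-CM}$. Their symmetric functions are analytic on the complex disk of this radius.

For $\theta\in[\theta_*+r/2,\theta_*+3r]$, lines of $\cR$ with different velocities are $cr$ apart. Thus each $e_k$ follows one cluster, say that of $g_i$ translated to the site $m$. By \eqref{types}, the point $x=(\theta,e_k(\theta))$ has no $r^C$-quasimode in $m\pm[R_0/2,100M]$. Adding boxes from Lemma~\ref{clean} to the $M$-net, we get an $R_0$-net for $\Lambda-m$ that is good at the translate of $x$. This translate is therefore $R_0$-localized. By (i), (ii) and continuity, the $e_k$ correspond bijectively, on this interval, to the core branches of the clusters in $\cR$. In particular $D\le K^2$. Consecutive core branches of one cluster correspond to consecutive $e_k$.

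\step{Step 5. A cluster is rigid near $E_0$.}
Fix a cluster of $\cR$ with $p\ge2$ core branches. For this step and the next, translate so that it is the cluster of $g_i$ at site $0$, and write $\Lambda$ for the translated box.

Let $s=\lceil N^{2/\alpha}\rceil$. By \eqref{isolated}, Step 2 at $x_i$ gives a box $[-s,s]\subset\tilde\Lambda\subset[-4s,4s]$. Choose $r_0\le\min(w^3,\rho_{8s}^5)$, with $1/r_0$ short, so that its net is good within $\sqrt{r_0}$ of $x_i$. In this neighborhood the zeros of $f_{\tilde\Lambda}$ are $R_0$-localized. By (i) and (ii) they form branches $\tilde G_1<\dots<\tilde G_p$, with $\tilde G_a$ within $e^{-cR}$ of $G_a$.

By Lemma~\ref{existence}(a), each $\tilde G_a(E_0)$ is within $e^{-cs}$ of an $\lfloor s/C_1\rfloor$-line. That line has velocity $v_i$ by Lemma~\ref{slopes}(b). So Lemma~\ref{slopes}(a) and Proposition~\ref{velocities}(a) give $|\tilde G_a'(E_0)-v_i|\le e^{-s^{\kappa/3}}$. Put $\vartheta_a=\tilde G_a(E_0)$. By Lemma~\ref{regular}(c),
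\begin{equation}\label{rigid0}
|\tilde G_b(E)-\tilde G_a(E)-(\vartheta_b-\vartheta_a)|\le e^{-N},\qquad|E-E_0|\le Cr_0.
\end{equation}
The differences $\vartheta_b-\vartheta_a$, $b\ne a$, are tiny and at least $e^{-CR_0}$ in modulus.

\step{Step 6. Transport of rigidity.}
We claim that if $e_k,e_{k'}$ correspond to $G_a,G_b$, then
\begin{equation}\label{rigid1}
|e_k(\theta)-e_{k'}(\theta+\vartheta_b-\vartheta_a)|\le\exp(-N^{\sigma/2}),\qquad\theta\in[\theta_*+r,\theta_*+2r].
\end{equation}
Fix such a point $x=(\theta,e_k(\theta))$. Let $\cI$ be the $R_0$-net for $\Lambda$ from Step 4, which is good at $x$. Put $\mu=\varpi(2w)+R_0^{-\sigma/2}$ and
\[
\phi_I(z,E)=L(E_0)+\mu-|I|^{-1}\log|f_I(z,E)|.
\]
For $|I|\ge R_0$ this function is plurisuperharmonic and nonnegative on $|\operatorname{Im}z|,|E-E_0|\le2w$. It is at most $2\mu$ at the real points of this domain where $I$ is good.

Let $\theta_0=g_i(E_0)$ and consider the complex curve
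\[
X=\{(z,E):f_\Lambda(z,E)=0,\ |z-\theta_0|\le w^2,\ |E-E_0|\le w\}.
\]
It contains $x$, and $|\theta-\theta_0|\le w^2/2$. On $X$ we have $|\operatorname{Im}E|\le C|\operatorname{Im}z|\le Cw^2$. Define
\[
\Phi=\sum_{I\in\cI}\phi_I(z,E)+\sum_{a'}\min_{b'\ne a'}\phi_\Lambda(z+\vartheta_{b'}-\vartheta_{a'},E)+\frac{\operatorname{Re}\,(E-E_0)^2+C'w^4}{w^2},
\]
with $C'$ so large that the last term is at least $|E-E_0|^2/w^2$ on $X$. Then $\Phi$ is plurisuperharmonic, $\Phi\ge0$ on $X$, and $\Phi\ge1$ on the part of $X$ where $|E-E_0|=w$.

We show that $\Phi\ge c_2$ on the part of $X$ over $U_0=[\theta_0-r_0,\theta_0+r_0]$, for a constant $c_2\in(0,1)$. There $E$ is real. We may assume that the first sum is less than $\gamma/100$. Then $(z,E)$ is $R_0$-localized by Step 2. By (ii) it is near a core branch, so $|E-E_0|\le Cr_0$. It has an $e^{-cN}$-quasimode in $\tilde\Lambda$, so $|z-\tilde G_{a'}(E)|\le e^{-cN}$ for some $a'$. Each point $(\tilde G_{b'}(E),E)$ is $R_0$-localized, and so has an $e^{-cN}$-quasimode in $\Lambda$. By \eqref{rigid0}, $f_\Lambda(z+\vartheta_{b'}-\vartheta_{a'},\cdot)$ therefore has a zero within $e^{-cN}$ of $E$. Cauchy's estimate and \eqref{upper} give $\phi_\Lambda(z+\vartheta_{b'}-\vartheta_{a'},E)\ge c$ for all $b'\ne a'$, as required.

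Let $\mathfrak h(z)$ be the harmonic measure of $U_0$ in the disk $|z-\theta_0|<w^2$. The function $\Phi-c_2\mathfrak h$ is nonnegative on the boundary of $X$ and over $U_0$, and superharmonic on the rest of $X$. By the minimum principle on analytic curves,
\[
\Phi(x)\ge c_2\mathfrak h(\theta)\ge c/\log(1/r_0)\ge c/\log\Omega.
\]
At $x$, the first and last terms of $\Phi$ add up to $O(\mu\log N+w^2)$, which is $o(1/\log\Omega)$ by \eqref{negligible}. So there is an $a'$ such that
\[
\phi_\Lambda(\theta+\vartheta_{b'}-\vartheta_{a'},e_k(\theta))\ge c/\log\Omega>2\mu\qquad\text{for all }b'\ne a'.
\]
By Lemma~\ref{spectral}, each $H_\Lambda(\theta+\vartheta_{b'}-\vartheta_{a'})$ has an eigenvalue within $\exp(-N^{\sigma/2})$ of $e_k(\theta)$. It belongs to our cluster, since the other clusters are $cr$ away. So each of the $p$ numbers $\theta+\vartheta_{b'}-\vartheta_{a'}$, $1\le b'\le p$, is within $e^{-cR}$ of one of the $p$ numbers $G_1(e_k(\theta)),\dots,G_p(e_k(\theta))$. Both lists are increasing and $e^{-CR_0}$-separated, so they match in order. Hence $a'=a$, and \eqref{rigid1} follows.

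\step{Step 7. Passing through the crossing.}
Let $\zeta=\vartheta_b-\vartheta_a$ and $U=[\theta_*-2r,\theta_*+2r]$. We claim that \eqref{rigid1} implies
\begin{equation}\label{rigid2}
|e_k(\theta)-e_{k'}(\theta+\zeta)|\le e^{-M^2},\qquad\theta\in U.
\end{equation}
Consider the $D^2$ functions $F_{jj'}(\theta)=e_j(\theta)-e_{j'}(\theta+\zeta)$. By the separation of eigenvalues, they are analytic and bounded by $1$ within complex distance $10\Delta$ of $U$, where $\Delta=e^{-CM}$. The polynomial $Q(T)=\prod(T-F_{jj'})$ has bounded analytic coefficients on $|\theta-\theta_*|<8r$.

Let $\nu(\lambda)$ be the minimum, over $\theta\in U$, of the number of these functions with modulus at most $e^{-\lambda}$ at $\theta$. Suppose that $\nu'$ of them are at most $e^{-\lambda}$ on a common interval of length $\Delta$ in $U$, with $\lambda\ge M^3$. The $\nu'$ lowest coefficients of $Q$ are then at most $Ce^{-\lambda}$ on that interval. By the two-constants theorem they are at most $Ce^{-c\lambda/M}$ on $U$. Since $D$ is bounded, we get
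\begin{equation}\label{smallroots}
\nu(\lambda/M^2)\ge\nu'.
\end{equation}

The function $\nu$ is monotone with values in $\{0,\dots,D^2\}$, and $\log N/\log M\to\infty$. So there is $\lambda\in[M^6,N^{\sigma/2}]$ with $\nu(\lambda)=\nu(\lambda/M^3)=:\nu$. Let $J\subset U$ be an interval of length $\Delta$. Some set $S_J$ of $\nu$ functions is bounded by $e^{-\lambda}$ on a subset of $J$ of relative measure at least $2^{-D^2}$. By the two-constants theorem, these functions are bounded by $e^{-c\lambda}$ on the tripled interval $3J$. By \eqref{smallroots} and the choice of $\lambda$, no further function is bounded by $e^{-c\lambda}$ on all of $J$. Hence $S_J$ is the same for overlapping intervals, and so is independent of $J$. By \eqref{rigid1} it contains $F_{kk'}$. This proves \eqref{rigid2}.

\step{Step 8. The contradiction.}
Take two consecutive core branches of any cluster in $\cR$, and let $e_k<e_{k+1}$ be the corresponding eigenvalues. By \eqref{rigid2},
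\begin{equation}\label{consecutive}
e_{k+1}(\theta)=e_k(\theta+\zeta)+O(e^{-M^2}),\qquad\theta\in U,
\end{equation}
where $\zeta$ is tiny and has the sign of the cluster's velocity. Since $e_{k+1}-e_k\ge e^{-CM}$, we have $e_k(\theta+\zeta)>e_k(\theta)$ throughout $U$. Thus $e_k$ is monotone up to a tiny error. By \eqref{picture}, $e_k(\theta_*)-E_*$ is tiny and $|e_k(\theta_*\pm r)-E_*|\ge cr$. So, as $\theta$ goes from $\theta_*-r$ to $\theta_*+r$, the eigenvalue $e_k$ passes from below $E_*-cr$ to above $E_*+cr$ if the velocity is positive, and the other way if it is negative.

The first case occurs for the cluster of $g_1$. The second cannot occur as well, because eigenvalues do not cross. Therefore
\begin{equation}\label{single}
\text{every cluster in $\cR$ of negative velocity has only one core branch.}
\end{equation}

Now use the pair in the cluster of $g_1$ found in Step 3, for which $\zeta\ge\eps/(3K)$. The decreasing line chosen in Step 4 lies above $e_{k+1}$ at $\theta_*-r$ and below $e_k$ at $\theta_*+r$. At some $\theta'$ it is midway between them. By \eqref{picture} and \eqref{negligible},
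\[
e_{k+1}(\theta')-e_k(\theta')\le2e^{-c_1\ell}=o(\zeta).
\]
Along a subsequence, the uniformly Lipschitz functions $u\mapsto(e_k(\theta'+\zeta u)-e_k(\theta'))/\zeta$ converge locally uniformly to a function $\tau$. By \eqref{consecutive}, the same rescaling takes $e_{k+1}$ to $\tau(\cdot+1)$, and $\tau(0)=\tau(1)$. The lines of $\cR$ either escape to infinity or converge to straight lines of slopes $1/v\ne0$, $v\in\cV$. By \eqref{picture}, the graphs of $\tau$ and $\tau(\cdot+1)$ lie in the union of these straight lines.

Since $\tau(0)=\tau(1)$, the graph of $\tau$ contains a segment of negative slope. The graph of $\tau(\cdot+1)$ contains its translate. So $\cR$ contains two lines of the same negative velocity at distance $\zeta(1+o(1))$. They belong to one cluster, which by (i) has at least two core branches. This contradicts \eqref{single}.
\end{proof}

\begin{corollary}\label{nodouble}
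Let $\beta>0$. For large $n$, no point $(\theta,E_0)$ has two $\exp(-n^\beta)$-quasimodes in $[-n,n]$ with disjoint supports.
\end{corollary}
\begin{proof}
Suppose that $\phi_1,\phi_2$ are such quasimodes, and put $\eta=\exp(-n^\beta)$ and $s=n^2$. Let $\Lambda$ be the box \eqref{sealedbox} at $(\theta,E_0)$. Its branches with $|G(E_0)-\theta|\le\eta^{1/4}$ are $s$-lines. For large $n$, Proposition~\ref{separation} shows that their values at $E_0$ are within $e^{-c_1s/C_0}$ of one another. One of these values, $\theta'$, is within $\eta/\rho_s$ of $\theta$.

By Lemma~\ref{regular}(b), all eigenvalues of $H_\Lambda(\theta')$ within $\sqrt\eta$ of $E_0$ are then within $e^{-cs}$ of $E_0$. Projecting $\phi_1,\phi_2$ onto the corresponding spectral subspace changes them by at most $C\sqrt\eta/\rho_s=o(1)$. Lemma~\ref{repulsion} with $I=[-n,n]$ now gives $e^{-cn^2}\ge e^{-Cn}$, which is false.
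\end{proof}

\section{Elimination of Resonances: Several Frequencies}\label{s:many}

Now $d\ge1$ is arbitrary. Call a point \emph{$(N,\eps)$-sparse} if there is a set $S\subset\R$ with at most $N^\eps$ elements such that the point has no $\exp(-N^\eps)$-quasimode in any subinterval of $[-N,N]$ at distance more than $N^\eps$ from $S$. The first lemma holds for every analytic potential.

\begin{lemma}\label{sparse}
Let $\eps\in(0,1)$. For almost every $\theta$ and every generalized eigenvalue $E\in\cJ$ of $H(\theta)$, the point $(\theta,E)$ is $(N,\eps)$-sparse for arbitrarily large $N$.
\end{lemma}
\begin{proof}
Let $n$ be large, and let $N_j=n^{K_1^j}$ for $0\le j\le d+1$, where $K_1$ is a large integer depending on $\eps$. Put $N_*=N_{d+1}$ and
\begin{gather*}
\rho=1/\lceil n^{\eps/(4d)}\rceil,\qquad\eta_1=\exp(-(\log n)^{4/\sigma}),\qquad\eta_2=\eta_1^{\log n},\\
\ell=\lceil(\log n)^{C}\rceil,\qquad\eta=\exp(-\ell^{\kappa/2}),
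\end{gather*}
with $C$ large. Let $B=[-\ell,\ell]$, and partition $\T^d$ into cubes $Q$ of side $\rho$. We shall remove sets of phases whose total measure tends to $0$ as $n\to\infty$.

\step{Step 1. Analytic eigenvalues.}
We claim that, outside cubes of total measure $\ell^C\rho$, each eigenvalue of $H_B$ below $\max\cJ+1/2$ extends analytically and boundedly to the complex $C_d\rho$-neighborhood of $Q$. Here $C_d$ is a large constant.

At any real phase, the spectrum of $H_B$ has a gap of length $c/\ell$ between $\max\cJ+1$ and $\max\cJ+2$. The discriminant of the eigenvalues below this gap is analytic in a complex $c/\ell$-neighborhood of the phase. It is at most $C^{\ell^2}$ there, and at least $e^{-C\ell^3}$ at real points by Lemma~\ref{repulsion}. In a smaller neighborhood, its Taylor polynomial $P$ of degree $\ell^4$ approximates it within $e^{-c\ell^4}$.

A nonzero polynomial $p$ of one variable satisfies $|p'|\le T|p|$ outside a set of measure $2(\deg p)^2/T$. So outside a real set of measure $\ell^C/T$ we have $|\partial_i\partial^\beta P|\le T|\partial^\beta P|$ for all $i$ and $\beta$. At such a point $\theta$, Taylor's formula gives $|P(z)|\ge|P(\theta)|/2$ for $|z-\theta|\le1/(4dT)$. The discriminant then has no zeros in this polydisk. Take $T=c/\rho$ and sum over $\ell^C$ neighborhoods to get the claim.

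\step{Step 2. Periods.}
Fix a remaining cube $Q$ and one of these eigenvalues $e$. Call $(q,p)\in\Z\times\Z^d$ a \emph{period} if $u=q\omega-p$ satisfies $|u|\le\rho$ and $|e(\cdot+u)-e|\le\eta_2$ on the real $(d+3)\rho$-neighborhood of $Q$. If $|u|\le\rho$ and $(q,p)$ is not a period, Cartan's estimate gives
\[
\mes\{\theta\in Q:|e(\theta+u)-e(\theta)|\le4\eta\}\le N_*^{-2}\rho^d.
\]
Remove the union $X$ of these sets over $|q|\le2N_*$. Summed over all $(Q,e)$, its measure is at most $C\ell/N_*$. Let $\Gamma_j$ be the set of periods with $|q|\le2N_j$.

Suppose first that $\Gamma_{d+1}$ contains $d+1$ independent vectors $\gamma_i$, with shifts $u_i$ and determinant $\Delta$. Given $\theta,\theta'\in Q$, choose $(q,p)$ with $|q|\le\eta_1^{-C}$ and $|\Delta(q\omega-p)-(\theta'-\theta)|\le\eta_1$. By Cramer's rule, $\Delta\cdot(q,p)=\sum c_i\gamma_i$ with integers $|c_i|\le\eta_1^{-C}$. The points $\theta+\sum\lfloor\tau c_i\rfloor u_i$, $0\le\tau\le1$, define a walk with steps $\pm u_i$ that stays within $(d+3)\rho$ of $Q$. Hence
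\[
|e(\theta)-e(\theta')|\le\eta_1^{-C}\eta_2+C\eta_1\le C\eta_1.
\]
So $e$ is within $C\eta_1$ of a constant $E^*$ on $Q$. If $E^*$ is near $\cJ$, remove the set $\mathcal B(E^*,2C\eta_1)$ of Lemma~\ref{generalized}(b). These sets have total measure at most $C\ell\rho^{-d}\exp(-c(\log n)^2)$.

Otherwise, $\Gamma_{j-1}$ and $\Gamma_j$ have the same rank, at most $d$, for some $j\ge1$. Then some nonzero integer vector $(k_0,k)$ of size at most $CN_{j-1}^d$ is orthogonal to $\Gamma_j$. For $(q,p)\in\Gamma_j$ this says that
\[
q(k_0+k\cdot\omega)=k\cdot(q\omega-p).
\]
If $k=0$, then $q=0$. If $k\ne0$, then \eqref{DC} gives $|q|\le N_{j-1}^C$. For large $K_1$ we conclude that $\#\Gamma_j\le N_j^{\eps/4}$.

\step{Step 3. Counting.}
In the second case, put $N=N_j$. Let $\nu(\theta)$ be the number of $|m|\le N$ for which $H_B(\theta+m\omega)$ has an eigenvalue within $2\eta$ of $e(\theta)$. Change variables to $\theta'=\theta+m\omega$, and sum over the $O(\ell)$ relevant eigenvalues $e_k$ of $H_B$:
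\[
\int_{Q\setminus X}\nu\,d\theta\le\sum_k\int_{\T^d}\#\{|m|\le N:\theta'-m\omega\in Q\setminus X,\ |e(\theta'-m\omega)-e_k(\theta')|\le2\eta\}\,d\theta'.
\]
Any two integers counted in the integrand differ by the first component of an element of $\Gamma_j$. So the right side is at most $C\ell N^{\eps/4}$. Remove the phases in $Q\setminus X$ with $\nu>N^\eps$. Summed over all $(Q,e)$, their measure is at most $C\ell^2\rho^{-d}n^{-3\eps/4}$, which tends to $0$.

By Fatou's lemma, almost every $\theta$ survives for infinitely many $n$. Let $E\in\cJ$ be a generalized eigenvalue of $H(\theta)$, and let $n$ be large. By Lemma~\ref{generalized}(a), $E$ is within $\eta$ of an eigenvalue $e(\theta)$ of $H_B(\theta)$. By Lemma~\ref{generalized}(b), the pair $(Q,e)$ falls under the second case. Let $S$ be the set of integers counted by $\nu(\theta)$. By Lemma~\ref{cutting}, an interval in $[-N,N]$ carrying an $\exp(-N^\eps)$-quasimode also carries an $\eta$-quasimode supported in some $m+B$ with $|m|\le N$. Then $m\in S$, so the interval is within $\ell$ of $S$.
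\end{proof}

In the next lemma the potential is $V+W_\xi$, and energies lie in a fixed bounded interval. The number $h$ can be chosen independently of $\xi$.

\begin{lemma}\label{transversal}
Let $\eps_1>0$, $\eps_2=(4A+2)\eps_1<1$, $K_2\ge1$, and $\theta\in\T^d$. For large $N$, the following event has probability at most $\exp(-N^{\eps_2}/2)$. There are boxes $\Lambda_1,\Lambda_2\subset[-N^{K_2},N^{K_2}]$ at distance at least $1$, with eigenvalues $e_1,e_2$ and normalized eigenfunctions $\psi_1,\psi_2$, such that
\begin{itemize}
\item $|e_1-e_2|\le\exp(-N^{\eps_2})$, and
\item $|\psi_1|\le\exp(-N^{\eps_1})$ outside the $N^{2\eps_1}$-neighborhood of a set $S$ with $\#S\le N^{\eps_1/2}$.
\end{itemize}
\end{lemma}
\begin{proof}
We first construct a perturbation that separates $e_1$ from $e_2$. Choose $t_0$ such that $|\psi_2|\ge cN^{-K_2}$ for $|t-t_0|\le cN^{-K_2}$. Put $\beta=cN^{-2A\eps_1}$ and $T=2\beta^{-2}N^{\eps_1}$. Let $Y$ be the set of vectors $m\omega-p$, $p\in\Z^d$, of length at most $\beta$ for which $t_0+m$ is within $\beta$ of a point of $\Lambda_1$ in the $N^{2\eps_1}$-neighborhood of $S$. By \eqref{DC}, each point of $S$ contributes at most one vector, so $\#Y\le N^{\eps_1/2}$. Also $m\ne0$, so all vectors in $Y$ have length at least $N^{-C}$. Using Euclidean norms, define
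\begin{align*}
F(\tau,y)&=e^{-T(\tau^2+|y|^2)}\prod_{y_*\in Y}|y-y_*|^2,\\
W(t,\varphi)&=\sum_{(m,p)\in\Z^{d+1}}F\big(t-t_0-m,\ \varphi-\theta-(t-m)\omega-p\big).
\end{align*}
Then $W$ is a function on $\T^{d+1}$ with $0\le W\le Ce^{\#Y}$, and it is bounded by $e^{CT}$ on any fixed complex strip. Along the orbit,
\[
W(t,\theta+t\omega)=\sum_{m,p}F(t-t_0-m,m\omega-p).
\]
Let $t\in\Lambda_1$ be within $N^{2\eps_1}$ of $S$. The terms whose argument has length at most $\beta$ vanish, and the others add up to at most $C\exp(\#Y-N^{\eps_1})$. Near $t_0$, the term $(m,p)=0$ is at least $cN^{-C\#Y}$. Hence
\[
\int W(t,\theta+t\omega)(\psi_2^2-\psi_1^2)\,dt\ge\exp(-N^{\eps_1}).
\]
The left side is the derivative of $e_2-e_1$ in the direction $W$. The Fourier coefficients of $W$ are at most $e^{CT-2r|k|}$. So for some coordinate $u\in\{\xi_k,\xi_k'\}$ we have $|\partial_u(e_2-e_1)|\ge e^{-CT}$. This derivative is at most $2be^{-r|k|}$, so $|k|\le CT$.

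There are at most $N^C$ choices of $\Lambda_1,\Lambda_2$ and $u$. Fix them and all other coordinates of $\xi$. Apply Lemma~\ref{approx} to both boxes, and consider the set of $(u,E_1,E_2)$ with
\[
(u,E_i)\in Z_i,\qquad|E_1-E_2|\le\exp(-N^{\eps_2}),\qquad|p_1^{(1)}-p_1^{(2)}|\ge e^{-CT}/2.
\]
It has at most $N^C$ components. Each projects to an interval of $u$ on which the difference of two eigenvalues is at most $2\exp(-N^{\eps_2})$ and has derivative at least $e^{-CT}/4$ in modulus. So the probability is at most $N^C\exp(CT-N^{\eps_2})$. Finally, $T=O(N^{(4A+1)\eps_1})$.
\end{proof}

\section{Proof of the Main Results}\label{s:proof}

The set $\{L>0\}$ is a countable union of compact intervals, so it suffices to treat generalized eigenvalues in one interval $\cJ$.

\begin{proof}[Proof of Theorem~\ref{main1}]
Let $\Theta_s$ be the union of the sets $\mathcal B(E^*,C\delta_s)$, where $E^*$ runs over the centers of those intervals of $\mathcal E_s$ that meet $\cJ$. It is covered by $s^C$ intervals of length $\exp(-c(\log s)^2)$. Therefore $\Theta=\limsup\Theta_s$ has Hausdorff dimension zero.

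Let $\theta\notin\Theta$, and let $y$ be a generalized eigenfunction with energy $E_0\in\cJ$. By Lemma~\ref{generalized}(b), $E_0$ is regular. By Lemma~\ref{generalized}(a), for large $n$ the point $(\theta,E_0)$ has an $\exp(-cn^{\kappa/2})$-quasimode in $[-\sqrt n/2,\sqrt n/2]$. By Corollary~\ref{nodouble} it has no $\exp(-n^{\alpha_0})$-quasimode in $\pm[\sqrt n,2n]$. Lemma~\ref{generalized}(c) gives \eqref{decay}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
The events in Lemma~\ref{transversal} are Borel in $(\xi,\theta)$. By the Borel--Cantelli lemma and Fubini's theorem, for almost every $\xi$ and almost every $\theta$ they occur for only finitely many $N$. We may assume this for all rational $\eps_1,K_2$ and all integer bounds on the energy. Fix such a $\xi$, and apply Sections~\ref{s:transfer}, \ref{s:green} and Lemma~\ref{sparse} to the potential $V+W_\xi$.

Take $C_2$ to be an integer, and choose $\eps$, the reciprocal of an integer, so small that $\eps_1=2C_2\eps$ gives $\eps_2<\min(\alpha_0,1/5)$. Put $K_2=2/\eps$. Let $\theta$ also satisfy Lemma~\ref{sparse}, and let $y$ be a generalized eigenfunction at $x=(\theta,E)$, with $E\in\cJ$. We claim that if $N$ is large and $x$ is $(N,\eps)$-sparse, then
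\begin{equation}\label{induction}
x\text{ has no }\exp(-2N^{\eps_2})\text{-quasimode in }\pm[3\sqrt N,N^{K_2}].
\end{equation}

Let $S$ be the set in the definition of sparseness. Each of the intervals $\pm[\sqrt N,2\sqrt N]$ contains a subinterval of length $2N^{1/3}$ at distance more than $N^\eps$ from $S$. By Lemma~\ref{clean} these contain good boxes of length at least $N^{1/3}$. Let $\Lambda_1$ be the convex hull of the two boxes. Cutting off $y$ in them shows that $H_{\Lambda_1}(\theta)$ has an eigenvalue $e_1$ within $\exp(-N^{1/4})$ of $E$.

If $t\in\Lambda_1$ is at distance at least $N^{2\eps_1}$ from $S\cup\partial\Lambda_1$, apply Lemma~\ref{clean} to the interval of length $N^{2\eps_1}$ centered at $t$. The resulting box is good at $(\theta,e_1)$, so \eqref{poisson} gives $|\psi_1(t)|\le\exp(-N^{\eps_1})$. A quasimode violating \eqref{induction} would therefore produce the event of Lemma~\ref{transversal}, with $S\cup\partial\Lambda_1$ in place of $S$. This proves the claim.

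Put $N'=N^{1/\eps}$. By \eqref{induction}, the point $x$ is $(N',\eps)$-sparse, with $S=\{0\}$. It also has no $\exp(-n^{\alpha_0})$-quasimode in $\pm[\sqrt n,2n]$ for $9N\le n\le9N'$. Lemma~\ref{sparse} provides a first large sparse scale, and by induction this conclusion holds for all large $n$. Lemma~\ref{generalized}(c) gives \eqref{decay}.
\end{proof}

\begin{thebibliography}{CGS06}
\bibitem[BG00]{BG00} J.~Bourgain and M.~Goldstein, On nonperturbative localization with quasi-periodic potential, \emph{Ann. of Math.} 152 (2000), 835--879.
\bibitem[Bje06]{Bje06} K.~Bjerkl\"ov, Positive Lyapunov exponents for continuous quasiperiodic Schr\"odinger equations, \emph{J. Math. Phys.} 47 (2006).
\bibitem[BKV17]{BKV} I.~Binder, D.~Kinzebulatov, and M.~Voda, Non-perturbative localization with quasiperiodic potential in continuous time, \emph{Comm. Math. Phys.} 351 (2017). Numbering follows arXiv:1512.06892.
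\bibitem[Bou05]{Bou05} J.~Bourgain, \emph{Green's Function Estimates for Lattice Schr\"odinger Operators and Applications}, Ann. of Math. Studies 158, Princeton, 2005.
\bibitem[CGS06]{CGS06} J.~Chan, M.~Goldstein, and W.~Schlag, On non-perturbative Anderson localization for $C^\alpha$ potentials generated by shifts and skew-shifts, arXiv:math/0607302.
\bibitem[Cha08]{Chan08} J.~Chan, Method of variations of potential of quasi-periodic Schr\"odinger equations, \emph{Geom. Funct. Anal.} 17 (2008).
\bibitem[CSZ26]{CSZ26} H.~Cao, Y.~Shi, and Z.~Zhang, Anderson localization and H\"older continuity of the integrated density of states for analytic quasiperiodic Schr\"odinger operators, arXiv:2603.07180.
\bibitem[FSW90]{FSW90} J.~Fr\"ohlich, T.~Spencer, and P.~Wittwer, Localization for a class of one-dimensional quasi-periodic Schr\"odinger operators, \emph{Comm. Math. Phys.} 132 (1990), 5--25.
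\bibitem[GJ26]{GJ26} L.~Ge and S.~Jitomirskaya, Supercritical Anderson localization for Diophantine frequencies, arXiv:2612.25132.
\bibitem[GS08]{GS08} M.~Goldstein and W.~Schlag, Fine properties of the integrated density of states and a quantitative separation property of the Dirichlet eigenvalues, \emph{Geom. Funct. Anal.} 18 (2008), 755--869.
\bibitem[GS11]{GS11} M.~Goldstein and W.~Schlag, On resonances and the formation of gaps in the spectrum of quasi-periodic Schr\"odinger equations, \emph{Ann. of Math.} 173 (2011), 337--475.
\bibitem[GSV16]{GSV16} M.~Goldstein, W.~Schlag, and M.~Voda, On localization and the spectrum of multi-frequency quasi-periodic operators, arXiv:1610.00380.
\bibitem[HSY26]{HSY26} R.~Han, W.~Schlag, and F.~Yang, Cantor spectrum at a fixed Diophantine frequency, arXiv:2611.31904.
\bibitem[Jit99]{Jit99} S.~Jitomirskaya, Metal-insulator transition for the almost Mathieu operator, \emph{Ann. of Math.} 150 (1999), 1159--1175.
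\bibitem[Liu18]{Liu18} W.~Liu, Continuous quasiperiodic Schr\"odinger operators with Gordon type potentials, \emph{J. Math. Phys.} 59 (2018).
\bibitem[Sim82]{Sim82} B.~Simon, Schr\"odinger semigroups, \emph{Bull. Amer. Math. Soc.} 7 (1982), 447--526.
\bibitem[SS91]{SS91} E.~Sorets and T.~Spencer, Positive Lyapunov exponents for Schr\"odinger operators with quasi-periodic potentials, \emph{Comm. Math. Phys.} 142 (1991), 543--566.
\end{thebibliography}

\end{document}
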